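# Desingularizing the shrinking cylinder: new self-shrinkers and a sharp obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We desingularize the union of the shrinking cylinder and the shrinking sphere in two ways. The first gives complete embedded self-shrinkers with two conical ends and proves a conjecture of Buzano, H. T. Nguyen and Schulz. The second gives closed embedded self-shrinkers with bounded entropy and unbounded diameter. We also settle the cylinder–plane desingularization begun by X. H. Nguyen in 2006. A Scherk core with $N$ periods can be continued along the cylinder to height $\sqrt{2\log N}+O(1)$ and no further, and it cannot be completed.

## 1. Introduction

A *self-shrinker* is a surface in $\mathbb R^3$ with $H+X\cdot\nu=0$, where $H\nu$ is the mean curvature vector. In cylindrical coordinates $(r,\theta,z)$, the basic examples are
$$\mathbb P=\{z=0\},\qquad \mathbb Y=\{r=1\},\qquad \mathbb S=\{r^2+z^2=2\}.$$

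### Known results

X. H. Nguyen [N1] began a programme to desingularize $\mathbb P\cup\mathbb Y$ by a Scherk surface with $N$ periods. Her main theorem constructs the *core*: an embedded self-shrinker with prescribed small symmetric boundary values, lying within distance $C/N$ of the intersection circle.

Complete surfaces were later obtained with the sphere in place of the cylinder, by Nguyen [N3] and by Kapouleas–Kleene–Møller [KKM]. Nguyen [N3] records that the cylinder problem remained open because of the behaviour along the cylindrical ends. She also records Angenent's suggestion that it might yield a counterexample to Ilmanen's cylinder rigidity conjecture.

Buzano, H. T. Nguyen and Schulz [BNS] constructed noncompact examples of every genus. On numerical evidence they conjectured that, for large $N$, there are $\mathbb D_N$-invariant embedded self-shrinkers of genus $2N-1$ with two conical ends that converge to $\mathbb S\cup\mathbb Y$.

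Other noncompact examples are in [Ke, IW, HMW, SZ]. Closed examples beyond the sphere and Angenent's torus are in [Mø, KMc, Pa]. To my knowledge, no configuration containing the cylinder has been desingularized, and no sequence of closed embedded self-shrinkers in $\mathbb R^3$ was known to have unbounded diameter.

### New results

Let $G_N$ be generated by $\theta\mapsto-\theta$, by $\theta\mapsto\theta+2\pi/N$, and by one of the two maps $(\theta,z)\mapsto(\theta,-z)$ and $(\theta,z)\mapsto(\theta+\pi/N,-z)$. Either choice contains a dihedral rotation group $\mathbb D_N$. Put
$$c_*=\left(\frac{2\log(1+\sqrt2)}{\sqrt{\pi e}}\right)^{1/4}.$$

**Theorem A.** *For every large $N$ and either choice of $G_N$, there are connected, complete, properly embedded, $G_N$-invariant self-shrinkers $\Sigma_N^+$ and $\Sigma_N^-$ of genus $2N-1$ with the following properties.*

1. *$\Sigma_N^+$ has exactly two ends. The upper end is smoothly asymptotic to a cone $r=\sigma_N(\theta)z$, where $\sigma_N=(c_*+o(1))N^{-1/4}$ uniformly in $\theta$.*
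2. *$\Sigma_N^-$ is closed and has diameter $(2/c_*+o(1))N^{1/4}$.*
3. *Both sequences converge to $\mathbb S\cup\mathbb Y$, locally smoothly and with multiplicity one away from $\mathbb S\cap\mathbb Y$. Their entropies tend to $4/e+\sqrt{2\pi/e}$.*

In particular, the conjecture of [BNS] holds.

For the plane, let $S_0=\{\sin y=\sinh x\sinh z\}$. Consider embedded self-shrinkers $\Sigma_N$, possibly with boundary, with the symmetries of [N1]. These are the half-turn about the $x$-axis and the reflections in the planes $\theta=\pi/2N+k\pi/N$. We call such a sequence *of Scherk type* if there are $r_N\to1$ and constants $\Lambda>0$ and $0<d\le 1/4$ such that:

- **(a)** $N(\Sigma_N-(r_N,0,0))\to S_0$ locally smoothly, with multiplicity one.
- **(b)** In the region $\Lambda/N\le\max(|r-r_N|,|z|)\le d$, the surface $\Sigma_N$ consists of four annular graphs $z=f^\pm(r,\theta)$ and $r=u^\pm(z,\theta)$. They have gradient at most $1/2$, and one crosses each sector bounded by $|z|=|r-r_N|$.

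**Theorem B.**

1. *There is a sequence of Scherk type, defined for all large $N$, that is properly embedded in $\{r<4/3,\ |z|<\sqrt{2\log N}-1\}$. Its vertical wings are uniformly $o(1)$-close to $\mathbb Y$ in $C^1$ for $|z|\ge d$.*
2. *In any sequence of Scherk type, for large $N$, the upper wing cannot be continued to $d\le z\le\sqrt{2\log N}+2$ as a self-shrinking graph $r=u$ with $|u-1|+|\nabla u|\le1/10$.*
3. *No sequence of Scherk type consisting of complete properly embedded self-shrinkers converges to $\mathbb P\cup\mathbb Y$ locally smoothly, with multiplicity one, away from $\mathbb P\cap\mathbb Y$.*

Thus the height $C/N$ in [N1] improves to $\sqrt{2\log N}$, which is sharp up to an additive constant. Unlike [N1], we do not prescribe boundary values.

### The mechanism

The cylinder has the Jacobi field $z^2-1$, so both gluing problems are degenerate. Complete ends realize this field with any small amplitude $\varepsilon$. They are conical for $\varepsilon>0$ and close up for $\varepsilon<0$. To leading order, the matching equation is $\varepsilon^2=c/N$. The constant $c$ is positive for the sphere, giving two solutions, and negative for the plane, giving none.

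The gluing framework, with bent Scherk wings and a substitute kernel, is due to Kapouleas [Ka]. The use of parabolic estimates on conical ends follows [KKM]. The extension step in §7.3 follows an idea of [CIM].

Throughout, $\chi$ is a smooth nondecreasing function equal to $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. We fix a Hölder exponent $\kappa\in(0,1)$. Constants are independent of $N$ and of the gluing parameters.

## 2. Ends close to the half-cylinder

A graph $r=u(z)$ is a self-shrinker exactly when
$$k:=\frac{u''}{1+u'^2}=zu'-u+\frac1u.\tag{1}$$
For $v=u-1$, this reads
$$v''-zv'+2v=R:=\frac{v^2}{1+v}+v'^2\Big(zv'-2v+\frac{v^2}{1+v}\Big).\tag{2}$$
Put $\phi=z^2-1$ and $w=e^{-z^2/2}$. Since $\phi''-z\phi'+2\phi=0$,
$$J:=w(\phi'v-\phi v')\qquad\text{satisfies}\qquad J'=-w\phi R.\tag{3}$$
Let $I_-=\int_0^1w\phi^3$ and $I_+=\int_1^\infty w\phi^3$. The Gaussian moments give
$$I_-+I_+=\tfrac12\sqrt{2\pi}\,(15-9+3-1)=4\sqrt{2\pi}.\tag{4}$$

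For small $\varepsilon\ne0$ we define a rotationally symmetric end $E_\varepsilon$.

- If $\varepsilon>0$, put $\sigma=\sqrt{2\varepsilon}$. By Kleene–Møller [KM, Theorem 3], equation (1) has a unique positive solution on $[0,\infty)$ asymptotic to $\sigma z$. It is convex and satisfies $u>\sigma z$ and $0<u'<\sigma$. Let $E_\varepsilon$ be this *trumpet*.
- If $\varepsilon<0$, put $a=(2|\varepsilon|)^{-1/2}$. Let $E_\varepsilon$ be the *cap*, the smooth rotationally symmetric solution meeting the axis at height $a$. Such solutions exist and depend smoothly on $a$; see [N3, §4] and [ADS].

The trumpets also depend continuously on $\varepsilon$ [KM]. For caps, the first-order part of the next lemma is in [ADS]. We need the second-order term for both signs.

**Lemma 1.** *For small $\varepsilon\neq0$, the end $E_\varepsilon$ is a graph $r=u_\varepsilon(z)$ over $[0,\infty)$ or $[0,a)$. As $\varepsilon\to0$,*
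$$\frac{u_\varepsilon-1}{\varepsilon}\to\phi\ \text{ in }C^\infty_{\rm loc}([0,\infty)),\qquad u_\varepsilon(1)=1+\frac{\sqrt e}2I_+\varepsilon^2+o(\varepsilon^2).$$
*Trumpets satisfy $(1+\sigma z)/3\le u_\varepsilon\le1+\sigma z$. For caps, $|A|\le Ca$, and $u_\varepsilon$ equals $1+o(1)$ on $[0,\sqrt a]$ and decreases afterwards.*

*Proof.* Put $Z=(2|\varepsilon|)^{-1/4}$ and $q=u^2-1$. By (1), $(q/z^2)'=2uk/z^3$. We first show that
$$q=2\varepsilon z^2+O(Z^{-3})\quad\text{on }[Z/2,2Z].\tag{5}$$

For a trumpet, $q/z^2$ increases to $\sigma^2$, so $u\le1+\sigma z$. Since $\int_0^\infty k\le\sigma$, we have
$$0\le\sigma^2-q/z^2\le2\sigma(1+\sigma z)z^{-3}.$$
This gives (5).

For a cap, $u'<0$ and $k<0$ near the tip. Let $(z_a,a)\subset(0,a)$ be the maximal interval on which the cap is a graph with $u'<0$. At a zero of $k$ in this interval, $k'=-u'/u^2>0$. Considering the largest zero shows that $k<0$ throughout.

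If $z_a<a/2$, concavity gives $|u'(a/2)|\le2u(a/2)/a$. Integrate $(q/z^2)'$ from $z$ to $a$, splitting the integral at $a/2$ if $z<a/2$. Since $k=(\arctan u')'$, we obtain
$$0\le \frac q{z^2}+\frac1{a^2}\le C\Big(\frac{u^2}{az^3}+\frac u{a^3}\Big)\le \frac{C(u^2+u)}{Za^2}\qquad\text{for }\max(z_a,Z/2)<z<a.$$
It follows that $u\le2$, and then that $q\le-z^2/(2a^2)$, on this interval. If $z_a\ge Z/2$, then $u'(z_a)=0$ and $u(z_a)<1$. This gives $k(z_a)>0$, a contradiction. So $z_a<Z/2$, and (5) follows.

In both cases, (5) and convexity or concavity give
$$v(Z)=\varepsilon\phi(Z)(1+O(Z^{-1})),\qquad |v'(Z)|\le C|\varepsilon|Z.$$
We now continue backwards. Suppose that $|v|\le K|\varepsilon|z^2$ and $|v'|\le K|\varepsilon|z$ on $[z_*,Z]\subset[2,Z]$. Then $|R|\le C_K\varepsilon^2z^4$ there. By (3),
$$|(v/\phi)'|=\frac{|J|}{w\phi^2}\le C|\varepsilon|Z^3z^{-4}e^{(z^2-Z^2)/2}+C_K\varepsilon^2z.\tag{6}$$
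The integral of the right side over $[2,Z]$ is $O_K(|\varepsilon|Z^{-2})$. Hence $v=\varepsilon\phi\,(1+o(1))$ on $[z_*,Z]$. Since $z^{-3}e^{z^2/2}$ increases for $z\ge2$, inequality (6) also gives $|v'|\le(C+o(1))|\varepsilon|z$, with $C$ independent of $K$. For a large fixed $K$, the assumed bounds therefore persist on all of $[2,Z]$.

By (6), the Cauchy data of $v/\varepsilon$ at $z=2$ converge to those of $\phi$. This proves the first limit. We have $J(1)=2e^{-1/2}v(1)$ and $J(Z)=o(\varepsilon^2)$. So (3) and dominated convergence give the expansion of $u_\varepsilon(1)$.

For trumpets, $u\ge\max(u(0),\sigma z)$ gives the lower bound. Caps are convex surfaces for $z\ge Z$, so $|A|\le|H|\le|X|\le a+1$ there. On $[0,Z]$, the bounds above and (1) control $|A|$. ∎

## 3. Scherk's surface

The profiles of $\mathbb S$ and $\mathbb Y$ cross at $p_0=(1,1)$ in the $(r,z)$-plane, at angle $\pi/4$. We label the outgoing directions and choose normals as follows:
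$$e_3=-e_1=(0,1),\qquad e_4=-e_2=\tfrac1{\sqrt2}(-1,1),$$
$$n_1=n_3=(1,0),\qquad n_2=n_4=\tfrac1{\sqrt2}(1,1).$$

Let $(x_1,x_2)$ be orthonormal coordinates whose first axis points along $e_3+e_4$. With $\vartheta=\pi/8$, Scherk's minimal surface $S\subset\mathbb R^2\times(\mathbb R/2\pi\mathbb Z)$ is
$$\cos^2\vartheta\,\cosh\frac{x_1}{\cos\vartheta}-\sin^2\vartheta\,\cosh\frac{x_2}{\sin\vartheta}=\cos y .$$
Its Gauss map is a conformal diffeomorphism onto the unit sphere minus four points; see [Ka, §2].

Outside a compact core, $S$ consists of four wings
$$\big(se_j+(b_j+h_j(s,y))n_j,\ y\big),\qquad s\ge s_0,$$
where $h_j$ and all its derivatives are $O(e^{-s})$. Comparing the dominant exponentials in the equation of $S$ shows that each asymptotic line is displaced *away from the $x_1$-axis* by the normal distance
$$b=\sin2\vartheta\,\log\cot\vartheta=\frac{\log(1+\sqrt2)}{\sqrt2}.$$
Thus
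$$b_2=b_3=b,\qquad b_1=b_4=-b.\tag{7}$$

Set $s=s_0$ on the core. Let $\|v\|_k$ be the supremum of $e^{s/2}$ times the $C^{k,\kappa}$ norm of $v$ on unit balls. Let $L_S=\Delta+|A|^2$. For $\alpha,\beta\in\mathbb R^4$, define
$$\zeta(\alpha,\beta)=\chi(s-s_0)(\alpha_j+\beta_js)\,n_j\cdot\nu\qquad\text{on wing }j,$$
extended by zero to the core. For $\mu\in\mathbb R^4$, put $\zeta_\mu=\zeta((0,0,\mu_1,\mu_2),(0,0,\mu_3,\mu_4))$.

**Lemma 2.** *Let $f$ be even in $y$, with $\|f\|_0<\infty$. There is a unique pair $(v,\mu)=:(\mathcal R_Sf,\Pi f)$, with $v$ even and $\|v\|_2<\infty$, such that $L_S(v+\zeta_\mu)=f$. The operators $\mathcal R_S$ and $\Pi$ are bounded. If $\alpha_1=\alpha_2=0$, then*
$$\Pi L_S\zeta(\alpha,\beta)=\big(\alpha_3+O(|\beta|),\ \alpha_4+O(|\beta|),\ \beta_1+\beta_3,\ \beta_2+\beta_4\big).\tag{8}$$

*Proof.* We use the Gauss map, as in [MR, Ka]. For $e\in\mathbb R^2$, Green's formula gives
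$$\int_S(e\cdot\nu)\,L_S\zeta(\alpha,\beta)=2\pi\sum_j\beta_j\,n_j\cdot e.\tag{9}$$
Hence exactly one choice of $\mu_3,\mu_4$ makes $f_0=f-L_S\zeta_{(0,0,\mu_3,\mu_4)}$ orthogonal to these functions $e\cdot\nu$. Any solution must use this choice. By parity, $f_0$ is also orthogonal to the $y$-component of $\nu$.

On the unit sphere, the equation $L_Sv_0=f_0$ becomes $(\Delta+2)v_0=2f_0/|A|^2$. The right side is $O(\mathrm{dist}^{-3/2})$ at the punctures, so it lies in $L^{5/4}$. It is orthogonal to the kernel. So there is an even solution $v_0\in W^{2,5/4}\subset C^0$.

On each wing, $v_0$ is bounded and its flat Laplacian is $O(e^{-s/2})$. Separation of variables and Schauder estimates give $v_0=\text{const}+O(e^{-s/2})$ in $C^{2,\kappa}$.

The bounded even Jacobi fields are exactly the functions $e\cdot\nu$ with $e\in\mathbb R^2$, since the punctures are removable. As $n_1$ and $n_2$ are independent, exactly one of these fields cancels the constants on wings 1 and 2. The two remaining constants determine $\mu_1$ and $\mu_2$.

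This proves existence and uniqueness. Boundedness follows from the open mapping theorem. Formula (8) follows from (9) and linearity. ∎

## 4. The initial surfaces

### Parameters

Let $x_*=\big(b/\sqrt{2\pi e}\big)^{1/2}$, so that $c_*=\sqrt{2x_*}$. Fix a sign, and let $\mathcal B\subset\mathbb R^4$ be the closed ball of radius $x_*/2$ about $(\pm x_*,\pm x_*,0,0)$. For $(x,x',\eta_2,\eta_4)\in\mathcal B$, put $\varepsilon=xN^{-1/2}$ and $\varepsilon'=x'N^{-1/2}$. We take four profile curves of rotationally symmetric self-shrinkers:

- $\Gamma_1$ is the solution $\tilde u$ of (1) with $\tilde u(0)=1-\varepsilon'$ and $\tilde u'(0)=0$.
- $\Gamma_2$ leaves $\{z=0\}$ orthogonally at $r=\sqrt2+\eta_2N^{-3/4}$.
- $\Gamma_3$ is the profile of $E_\varepsilon$.
- $\Gamma_4$ leaves the axis orthogonally at $z=\sqrt2+\eta_4N^{-3/4}$.

Smooth dependence on initial data, together with (3), gives
$$\tilde u=1+\varepsilon'\phi+O(N^{-1})\ \text{ in }C^k([0,2]),\qquad \tilde u(1)=1-\tfrac{\sqrt e}2I_-\varepsilon'^2+o(N^{-1}).\tag{10}$$

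By transversality, there is a unique $p=(r_p,z_p)$ near $p_0$ with $p+b_jn_j/N\in\Gamma_j$ for $j=1,2$. Since $\phi(1)=0$,
$$z_p=1+O(N^{-3/4}),\qquad r_p=1+O(N^{-1}).$$
Near $p$, write $\Gamma_j$ as $t\mapsto p+te_j+\gamma_j(t)n_j$. We measure its mismatch with the $j$th Scherk wing by
$$\alpha_j=N\gamma_j(0)-b_j,\qquad\beta_j=\gamma_j'(0).$$
Then $\alpha_1=\alpha_2=0$ and $|\beta|\le CN^{-1/2}$.

**Lemma 3.** *There is an invertible $2\times2$ matrix $D$ such that, uniformly on $\mathcal B$,*
$$\alpha_3\to\tfrac{\sqrt e}2(I_+x^2+I_-x'^2)-2b,\qquad N^{1/2}(\beta_1+\beta_3)\to2(x-x'),$$
$$N^{3/4}\big(\alpha_4/N,\ \beta_2+\beta_4\big)\to D(\eta_2,\eta_4).$$

*Proof.* By (7), we have $\alpha_3=N(u_\varepsilon-\tilde u)(z_p)-2b$. Also $\beta_1+\beta_3=(u_\varepsilon-\tilde u)'(z_p)$. Replacing $z_p$ by $1$ changes $\alpha_3$ by $O(N^{-1/4})$. So Lemma 1 and (10) give the first two limits.

The derivatives of $\Gamma_2$ and $\Gamma_4$ with respect to their initial points are nonzero rotationally symmetric Jacobi fields of $\mathbb S$. The third limit holds with the columns of $D$ equal, up to sign, to their Cauchy data at $p_0$. The first field is even across the equator, and the second is regular at the pole. If they were proportional, $\mathbb S$ would have a nonzero global Jacobi field. But its Jacobi operator is $\frac12(\Delta_{S^2}+4)$, and $4$ is not of the form $k(k+1)$. ∎

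### Construction

Put $\delta=N^{-2/5}$ and $\ell=1/\delta$. Call a parameter in $\mathcal B$ *admissible* if $|\alpha|\le\delta$. Until §6 we consider only admissible parameters.

We dilate space by $N$, but $r$ and $z$ continue to denote the undilated coordinates. The equation becomes $\mathcal H:=H+N^{-2}X\cdot\nu=0$. In the chart
$$(r,z)=p+\xi/N,\qquad \theta=y/N,$$
the dilated metric is $|d\xi|^2+(r_p+\xi_1/N)^2dy^2$. It differs from the flat metric by $O((1+|\xi|)/N)$.

In this chart, keep the core of $S$. On wing $j$, for $s\le5\ell$, replace $b_j+h_j$ by
$$b_j+\chi(s-s_0)\big(N\gamma_j(s/N)-b_j\big)+\big(1-\chi(s-4\ell)\big)h_j .$$
Beyond $s=5\ell$, continue along the dilated surface of revolution $W_j$ generated by $\Gamma_j$. Stop $W_1$ and $W_2$ at $z=0$, and extend to $z<0$ by $G_N$.

This gives a smooth, connected, properly embedded surface $M$. It is compact if $\varepsilon<0$ and has two ends if $\varepsilon>0$. Extend $s$ beyond $5\ell$ by meridian arclength, and then to the lower half by symmetry. This defines the norms $\|\cdot\|_k$ on $M$. All functions on $M$ are taken to be $G_N$-invariant.

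We perturb $M$ along an invariant vector field $V$ with $V\cdot\nu=1$. We take $V=\nu$, except on the trumpets. There $V=e_r/(e_r\cdot\nu)$ for $|z|\ge3$, and we interpolate on $2\le|z|\le3$. Let $M_v$ be the surface $X+vV$, with unit normal $\nu_v$, and write
$$\mathcal F(v):=\frac{\mathcal H(M_v)}{V\cdot\nu_v}=\mathcal F(0)+Lv+Q(v).$$
Since $\mathcal H=0$ wherever $V\ne\nu$, the linear part is
$$L=\Delta+|A|^2+N^{-2}(1-X\cdot\nabla).$$

Let $\psi_0=1-\chi(s/\ell-2)$ and $\tilde\psi_0=1-\chi(s/\ell-3)$.

**Lemma 4.** $\ \|\mathcal F(0)-\psi_0L_S\zeta(\alpha,\beta)\|_0\le C(N^{-1}+|\alpha|^2+|\beta|^2)$.

*Proof.* Put $g=N\gamma_j(s/N)$ and $g_0=b_j+\alpha_j+\beta_js$. Then $g-g_0$ and its derivatives are $O((1+s)^2/N)$. On $s\le s_0+1$, the claim is Taylor's formula, because $\zeta$ is the normal component of the first-order displacement of $S$.

On $s\ge s_0+1$, let $\mathcal H_N$ be the operator $\mathcal H$ on graphs in our chart, and let $\mathcal H_\infty$ be the flat mean curvature operator. Both $\mathcal H_N(g)$ and $\mathcal H_\infty(g_0)$ vanish. Integrating the two linearizations in the direction $h_j$ gives
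$$\mathcal H_N(g+h_j)=\mathcal H_\infty(g_0+h_j)+O\big((1+s)^2e^{-s}/N\big).$$
The first term on the right is independent of $\alpha_j$ and vanishes at $\beta_j=0$. All its $\beta_j$-derivatives are $O(e^{-s})$. So it equals $L_S\zeta+O(|\beta|^2e^{-s})$. These estimates also hold after differentiation.

Finally, on $s\ge2\ell$ both functions in the statement are $O(se^{-s})$, and both vanish for $s\ge4\ell+1$. ∎

## 5. Solving the equation modulo four functions

### 5.1. Compact wings

Let $W$ be the $N$-dilate of a compact rotationally symmetric self-shrinker, with meridian arclength $t\in[0,T]$. We assume that $t=0$ is a boundary circle, and that $t=T$ is a boundary circle, a pole, or a circle where $W$ meets $\{z=0\}$ orthogonally. In the last case we double $W$ across $z=0$, and consider functions whose circular averages are even.

We also assume that
$$r\le\tfrac32,\qquad r(t')\le Cr(t)\ \text{ for }t\le t'\le T,\qquad |X|+|A|=o(N)\ \text{ before dilation}.$$
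By Lemma 1, this covers $W_1$, $W_2$, $W_4$, the caps, and the trumpets truncated at $z=32$. We define the norms using $t$ in place of $s$. On our wings, $t=s+O(1)$.

**Lemma 5.** *On functions that are $2\pi$-periodic in $y$, the operator $L_W$ has a linear right inverse $\mathcal R_W$. It satisfies $\|\mathcal R_Wf\|_2\le C\|f\|_0$, where the left norm is taken at distance at least $2$ from $\partial W$.*

*Proof.* We have
$$L_W=\partial_t^2+(r_t/r+c_1)\partial_t+r^{-2}\partial_y^2+c_0,$$
where $|r_t|\le1/N$ and the functions $c_0(t),c_1(t)$ are $o(1)$. We treat the circular average of $f$ and the remainder separately.

*The average.* Put $\omega=r\exp\int c_1$. Then $\omega(t'')/\omega(t')\le Ce^{(t''-t')/8}$ for $t'\le t''$. We solve with zero Cauchy data at $T$:
$$v(t)=\int_t^T\!\!\int_{t'}^T\frac{\omega(t'')}{\omega(t')}\,(f-c_0v)(t'')\,dt''\,dt'.$$
The double integral is uniformly bounded as an operator for the norm $\sup e^{t/2}|\cdot|$. Since $c_0=o(1)$, a Neumann series gives $|v|\le C\|f\|_0e^{-t/2}$. The solution is regular at a pole and extends evenly in the doubled case.

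*The remainder.* We solve the Dirichlet problem among functions with zero circular averages. Let $m(t)=\|v(t,\cdot)\|_{L^2(dy)}$. Where $m>0$, Wirtinger's inequality gives
$$m''+(r_t/r+c_1)m'+(c_0-r^{-2})m\ge-\|f(t,\cdot)\|_{L^2(dy)}.$$
The function $B=e^{-T/2}\cosh((T-t)/2)$ is comparable to $e^{-t/2}$ on $[0,T]$ and is even about $T$. Since $r^{-2}\ge4/9>1/4$, the operator on the left sends $B$ to at most $-B/10$.

Also, $m$ vanishes on $\partial W$ and at a pole. Evaluating at a maximum of $m/B$ gives $m\le C\|f\|_0B$. This proves uniqueness, and existence follows from the Fredholm alternative.

The surfaces $W$ have uniformly bounded geometry, so local elliptic estimates finish the proof. ∎

### 5.2. The conical end

In this subsection $\varepsilon>0$, $u=u_\varepsilon$, and $\sigma\asymp N^{-1/4}$. We work without dilation.

A graph $r=U(z,\theta,\tau)$ moves by mean curvature when $U_\tau=\mathcal A(U)$, where
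$$\mathcal A(U)=\frac{(U^2+U_\theta^2)U_{zz}+(1+U_z^2)U_{\theta\theta}-2U_zU_\theta U_{z\theta}-U_\theta^2/U}{U^2(1+U_z^2)+U_\theta^2}-\frac1U .$$
The shrinker equation is $\mathcal E(u):=\mathcal A(u)-zu_z+u=0$. Its linearization at the trumpet is
$$\mathcal E'v=\frac{v_{zz}}{1+u'^2}+\frac{v_{\theta\theta}}{u^2}-\Big(z+\frac{2u'u''}{(1+u'^2)^2}\Big)v_z+\Big(1+\frac1{u^2}\Big)v.$$
With $\lambda=\sqrt{-2\tau}$, put $v^+=\lambda v(z/\lambda,\theta)$ and $f^-=\lambda^{-1}f(z/\lambda,\theta)$. Then
$$\mathcal E(u+v)^-=\mathcal A(u^++v^+)-\partial_\tau(u^++v^+).\tag{11}$$

For $z_0\ge200$, put $\rho=1+N^{-1/4}z_0$ and
$$\mathcal Q_i(z_0)=\{|z-z_0|\le i\rho,\ \ -\tfrac12-i^2\rho^2\le\tau\le-\tfrac12\}\times S^1.$$
On these sets we use the coordinates $((z-z_0)/\rho,\ \theta,\ (\tau+\frac12)/\rho^2)$. For functions on $z\ge12$, define
$$[v]_2=\|v\|_{C^{2,\kappa}(12\le z\le210)}+\sup_{z_0}\|v^+/\rho\|_{C^{2+\kappa,1+\kappa/2}(\mathcal Q_1(z_0))},$$
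$$[f]_0=\|f\|_{C^{0,\kappa}(12\le z\le210)}+\sup_{z_0}\|\rho f^-\|_{C^{\kappa,\kappa/2}(\mathcal Q_1(z_0))}.$$

We record three facts, valid for large $N$.

1. On $\mathcal Q_2$ we have $z/\lambda\ge(z_0-2\rho)/(3\rho)\ge40$. So the suprema involve only values of $v$ and $f$ on $z\ge40$.
2. Using $\mathcal Q_2$ in place of $\mathcal Q_1$ gives uniformly equivalent norms. For bounded $z_0$, both are controlled by ordinary Hölder norms. For large $z_0$, each point of $\mathcal Q_2(z_0)$ lies at the top centre of a parabolic dilate of another $\mathcal Q_1$, and this dilate has size comparable to $\rho$.
3. All derivatives of $u^+/\rho$ are uniformly bounded on $\mathcal Q_2$. Indeed, $u^+\asymp\rho$ and $|u^+_z|\le\sigma$ on $\mathcal Q_3$, by Lemma 1. So interior estimates apply to $U_\tau=U_{zz}/(1+U_z^2)-1/U$.

**Lemma 6.** *If $[f]_0<\infty$, there is a unique $v$ with $\mathcal E'v=f$, $v|_{z=12}=0$ and $[v]_2<\infty$. It satisfies $[v]_2\le CN^3[f]_0$.*

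*Proof.* Put $g=1+\sigma z$ and $B=z^{12}g^{-11}$. Then
$$zB'/B=1+11/g,\qquad B''/B=132/(z^2g^2).$$
Since $u'u''\ge0$ and $u\ge g/3$, for $z\ge12$ we get
$$\mathcal E'B\le\Big(\frac{132}{z^2g^2}+\frac9{g^2}-\frac{11}g\Big)B\le-\frac Bg\le-\frac1g .$$
Also $|f|\le C[f]_0/g$. Solve the Dirichlet problem on an exhaustion by finite cylinders, using the positive supersolution $B$. In the limit we obtain a solution with
$$|v|\le C[f]_0B\le C\sigma^{-12}g\,[f]_0.$$

Elliptic Schauder estimates control the first term of $[v]_2$. For the second, apply interior parabolic Schauder estimates to the linearization of (11), using facts 1–3.

Finally, $\mathcal E'z^{12}<0$ for $z\ge12$. This gives uniqueness among functions of linear growth. ∎

On the trumpet, for $z\ge3$, we have
$$\mathcal F(v)=N^{-1}\nu_r\,\mathcal E\big(u+v/(N\nu_r)\big),\qquad \nu_r=\pm(1+u'^2)^{-1/2}.$$
By fact 3, multiplication by $\nu_r^{\pm1}$ is uniformly bounded for both norms. So Lemma 6 gives a right inverse $\mathcal R_\infty$ of $L$ on $z\ge12$, of norm at most $N^C$.

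### 5.3. The global problem

If $\varepsilon<0$, put $\|v\|_{\mathcal X}=\|v\|_2$ and $\|f\|_{\mathcal Y}=\|f\|_0$. If $\varepsilon>0$, put $\psi_\infty=\chi(z-20)$ and
$$\|v\|_{\mathcal X}=\|v\|_{2,\{|z|\le22\}}+e^{7N}[\psi_\infty v]_2,\qquad \|f\|_{\mathcal Y}=\|f\|_{0,\{|z|\le22\}}+e^{12N}[\psi_\infty f]_0.$$
On bounded parts of the trumpet, $s=N(z-1+o(1))$. Hence
$$e^{-s/2}\ge e^{-11N}\ \ (z\le22),\qquad e^{-s/2}\le e^{-9N}\ \ (z\ge20),\qquad e^{-s/2}\le e^{-14N}\ \ (z\ge30).\tag{12}$$

**Proposition 7.** *For large $N$ and each admissible parameter, there are $v$ and $\mu\in\mathbb R^4$ such that*
$$\mathcal F(v)+\tilde\psi_0L_S\zeta_\mu=0,\qquad\|v\|_{\mathcal X}\le C\delta,$$
$$\mu=-\Pi L_S\zeta(\alpha,\beta)+O\big(N^{-1}+\delta|\alpha|+\delta|\beta|\big).\tag{13}$$
*The vector $\mu$ depends continuously on the parameter.*

*Proof.* Put $\mathcal L(v,\mu)=Lv+\tilde\psi_0L_S\zeta_\mu$. On wing $j$, put $\psi_j=\chi(s/\ell-2)$ and $\tilde\psi_j=\chi(s/\ell-1)$. We write all formulas on the upper half of $M$.

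*A right inverse for $\varepsilon<0$.* Define
$$\mathcal R_0f=\Big(\tilde\psi_0\mathcal R_S(\psi_0f)+\sum_{j=1}^4\tilde\psi_j\mathcal R_{W_j}(\psi_jf),\ \ \Pi(\psi_0f)\Big).$$
This operator is uniformly bounded, by Lemmas 2 and 5.

On $s\le5\ell$, the coefficients of $L-L_S$ are $O(|\alpha|+|\beta|+\ell/N+e^{-\ell})=O(\delta)$. On $s\ge\ell$, those of $L-L_{W_j}$ are $O(e^{-\ell})$, and they vanish for $s\ge5\ell$. The derivatives of the cutoffs are $O(\delta)$. Hence $\mathcal L\mathcal R_0=I+O(\delta)$.

*A right inverse for $\varepsilon>0$.* Truncate $W_3$ at $z=32$, and replace the term $j=3$ by
$$\big(1-\chi(z-30)\big)\tilde\psi_3\,\mathcal R_{W_3}\big(\psi_3(1-\psi_\infty)f\big)+\chi(z-13)\,\mathcal R_\infty(\psi_\infty f).$$
Suppose that $\|f\|_{\mathcal Y}\le1$.

By (12), the first summand has size at most $N^Ce^{-9N}$ on $z\ge20$. So it is bounded in $\mathcal X$. Its new cutoff error is supported in $30\le z\le31$ and has size at most $N^Ce^{-14N}$.

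The second summand has $[\cdot]_2$-norm at most $N^Ce^{-12N}$. So it too is bounded in $\mathcal X$. Its cutoff error is supported in $13\le z\le14$ and has size at most $N^Ce^{-12N}$.

By (12), both new errors have $\mathcal Y$-norm at most $N^Ce^{-N}$. Again $\mathcal L\mathcal R_0=I+O(\delta)$.

In either case, $\mathcal R=\mathcal R_0(\mathcal L\mathcal R_0)^{-1}=\mathcal R_0+O(\delta)$ is a uniformly bounded right inverse of $\mathcal L$.

*The nonlinear problem.* For small $v,v'\in\mathcal X$ we have
$$\|Q(v)-Q(v')\|_{\mathcal Y}\le C\big(\|v\|_{\mathcal X}+\|v'\|_{\mathcal X}\big)\|v-v'\|_{\mathcal X}.$$
For the norm $\|\cdot\|_0$, this follows from the uniformly bounded geometry of $M$. For $[\cdot]_0$, apply Taylor's formula to $\mathcal A$ in (11), using fact 3. The resulting factor is $N^Ce^{12N}e^{-14N}\le1$.

Write $(v,\mu)=\mathcal Rf$. The equation becomes $f=-\mathcal F(0)-Q(v)$. By Lemma 4,
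$$\|\mathcal F(0)\|_{\mathcal Y}\le C(N^{-1}+|\alpha|+|\beta|)\le C\delta.$$
The contraction principle gives a solution $f=-\mathcal F(0)+O(\|\mathcal F(0)\|_{\mathcal Y}^2)$. Therefore
$$\mu=-\Pi(\psi_0\mathcal F(0))+O(\delta\|\mathcal F(0)\|_{\mathcal Y}),$$
and Lemma 4 gives (13).

*Continuity.* Fix $N$. Identify the surfaces for different parameters through $S$ on $s\le5\ell$, and through $(z,\theta)$ on the trumpets for $z\ge2$. On the remaining compact pieces, use a continuous family of rotation-equivariant diffeomorphisms.

The coefficients of all our operators then vary continuously in every $C^k$. On the trumpets this holds uniformly over the sets $\mathcal Q_2(z_0)$. Indeed, $\sigma z\le u\le1+\sigma z$ makes $u/(1+z)$ continuous in $\sigma$ in the supremum norm, and we interpolate using fact 3.

Each local solution operator is built from inverses of isomorphisms between fixed Banach spaces. So $\mathcal R$ varies continuously in operator norm, and the fixed point varies continuously as well. ∎

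## 6. Proof of Theorem A

By (8) and (13), on the closed set of admissible parameters we have
$$-\mu=(\alpha_3,\ \alpha_4,\ \beta_1+\beta_3,\ \beta_2+\beta_4)+(d_1,d_2,d_3,d_4),$$
where the $d_i$ are continuous and
$$|d_1|,|d_2|\le CN^{-1/2},\qquad |d_3|,|d_4|\le CN^{-4/5}.$$
By Tietze's theorem, extend the $d_i$ continuously to $\mathcal B$ with the same bounds. This extends $\mu$ to $\mathcal B$.

By Lemma 3, the maps $-(\mu_1,\ N^{1/2}\mu_3,\ N^{-1/4}\mu_2,\ N^{3/4}\mu_4)$ converge uniformly on $\mathcal B$ to
$$\Big(\tfrac{\sqrt e}2(I_+x^2+I_-x'^2)-2b,\ \ 2(x-x'),\ \ D(\eta_2,\eta_4)\Big).$$
By (4), the first component equals $2\sqrt{2\pi e}\,x^2-2b$ when $x=x'$. So the only zero of the limit in $\mathcal B$ is the centre, and this zero is nondegenerate. By Brouwer degree, $\mu$ has a zero for every large $N$, and these zeros tend to the centre.

At such a zero, $|\alpha|\le|d_1|+|d_2|\le CN^{-1/2}<\delta$. The parameter is therefore admissible, and Proposition 7 gives $\mathcal F(v)=0$. Define $\Sigma_N^\pm=N^{-1}M_v$, with the sign chosen in §4. It is a smooth self-shrinker by elliptic regularity.

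**Embeddedness.** In the dilated scale, $M$ has a tubular neighbourhood of uniform width. Indeed, it is close to the embedded surface $S$ near each junction, its wings diverge at definite angles, and the long caps are convex with curvature $o(1)$. The perturbation is $O(\delta)$ in $C^2$, except on the far part of a trumpet. There it changes the undilated radial graph $u$ by at most $e^{-6N}u$. So $M_v$ is complete and properly embedded.

**Topology.** Each Scherk period has Euler characteristic $-2$, and there are $2N$ periods. The two polar discs contribute $2$. The long caps, when present, contribute another $2$. So $\Sigma_N^+$ has Euler characteristic $2-4N$ and two ends, while $\Sigma_N^-$ is closed with Euler characteristic $4-4N$. Both have genus $2N-1$.

**Ends and diameter.** Since $x\to\pm x_*$,
$$\sigma=(c_*+o(1))N^{-1/4},\qquad a=(c_*^{-1}+o(1))N^{1/4}.$$
The second formula gives the diameter of $\Sigma_N^-$.

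Let $r=\hat u(z,\theta)$ be the upper end of $\Sigma_N^+$. For fixed $N$, the flow $\hat u^+$ is bounded in $C^{2+\kappa,1+\kappa/2}$ and bounded away from zero on $1\le z\le2$, as $\tau\uparrow0$. By parabolic regularity it extends smoothly to $\tau=0$. By self-similarity the limit has the form $\sigma_N(\theta)z$, and $|\sigma_N-\sigma|\le e^{-6N}\sigma$.

**Convergence.** Local convergence follows from the construction, Lemma 1 and the decay of $v$. The entropy of a self-shrinker with polynomial area growth is $\frac1{2\pi}\int e^{-|X|^2/2}$ [CM]. The caps and trumpets have uniformly small Gaussian tails, and the junctions have area $o(1)$. So the entropies tend to the sum of those of $\mathbb S$ and $\mathbb Y$. ∎

## 7. Proof of Theorem B

### 7.1. Existence: part 1

We apply §§4–5 with $S_0$ in place of $S$, with $p=(1,0)$, and with the symmetries of [N1]. Functions are now even under the reflections and odd under the half-turn. All offsets $b_j$ vanish.

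The horizontal wings are the unit disc and the flat annulus $1\le r\le3/2$. The vertical wings are the graph $r=1+v(z)$, for $0\le z\le\sqrt{2\log N}-\frac12$, and its mirror image. Here $v$ solves (2) with
$$v(0)=0,\qquad v'(0)=\beta,\qquad|\beta|\le N^{-1}\log N.$$

We check that $v$ exists and stays small on this interval. While $m=(v'^2+2v^2)^{1/2}$ is at most $1/2$, equation (2) gives $m'\le zm+C(1+z)m^2$. On our interval $|\beta|e^{z^2/2}=o(1)$. A continuity argument therefore gives $m\le2|\beta|e^{z^2/2}=o(1)$. So Lemma 5 applies to all four wings.

In this symmetry class, Lemma 2 holds with a single parameter $\mu\in\mathbb R$, where
$$\zeta_\mu=\mu\,\chi(s-s_0)\,s\,\nu_x\quad\text{on the two vertical wings}.$$
To see this, note that $\nu_x$ is the only component of $\nu$ with the required symmetries. By (9), its pairing with $L_{S_0}\zeta_\mu$ is $4\pi\mu$, and this determines $\mu$. The bounded solution obtained on the sphere tends to zero on the horizontal wings, by oddness. Its limits on the vertical wings are related by the half-turn, and a unique multiple of $\nu_x$ removes both.

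The operators of Lemma 5 commute with the symmetries. So Lemma 4 and the compact case of Proposition 7 apply with the same proofs. Near the outer boundary circles, which have radius comparable to $1$, we use boundary Schauder estimates in Lemma 5. We obtain a continuous function
$$\mu(\beta)=-\beta+O(N^{-1}+\delta|\beta|).$$
It changes sign on $|\beta|\le N^{-1}\log N$. A zero gives the required embedded self-shrinker. ∎

### 7.2. The obstruction: part 2

**Proposition 8.** *Let $\Sigma_N$ be of Scherk type. Suppose its upper wing continues as a graph $r=u$ with $|u-1|+|\nabla u|\le1/10$ on $d\le z<Z$, where $Z=Z_N\to\infty$ and $Z\le\log N$. Then*
$$N^{-1}\le CZ^4e^{-(Z-1)^2/2}.$$
*Moreover, $u-1$ and each of its derivatives tend to zero uniformly on $[1,Z-3]$.*

Taking $Z=\sqrt{2\log N}+2$ violates the inequality for large $N$. So the proposition implies part 2.

*Proof.* Put $h=(\log N)^2/N$ and $Z'=Z-1$. We write $O(N^{-\infty})$ for quantities smaller than every power of $1/N$.

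**Step 1: the wings are almost rotationally symmetric.** Dilate one of the four graphs by $N$. Use $y=N\theta$ and the dilated longitudinal coordinate $s$. Interior estimates bound all derivatives of positive order of the graph function.

Its $y$-derivative solves a uniformly elliptic linear equation with bounded coefficients, whose zeroth-order coefficient is $o(1)$. This derivative vanishes on the mirror lines, which bound strips of width $\pi$. On such a strip, translated to $0\le y\le\pi$, the function
$$(2e^{K\pi}-e^{Ky})\cosh\big(c(s-s_1)\big)$$
is a positive supersolution for every $s_1$, provided we fix $K$ large and then $c$ small.

The maximum principle and interior estimates now show that the $\theta$-derivative of the graph, with all its derivatives, is $O(N^{-\infty})$ at undilated distance at least $h/2$ from the ends of the wing.

The functions $f^\pm$ are odd in $\theta$. So they are $O(N^{-\infty})$ in $C^1$ near $|r-r_N|=h$. Let $1+v(z)$ be the circular average of $u$. On $[h,Z']$, the function $v$ solves (2) up to $O(N^{-\infty})$. Put $\varepsilon=-v(h)$, and note that $\varepsilon\to0$.

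**Step 2: the core forces $J(h)$ to be negative, up to $o(\varepsilon^2)$.** For the vector field $Y=r^{-1}e^{r^2/2}e_r$, a direct computation gives
$$e^{-|X|^2/2}(\operatorname{div}_\Sigma Y-X\cdot Y)=-e^{-z^2/2}r^{-2}\big((r^2-1)\nu_r^2+\nu_\theta^2\big).$$
Apply the first variation formula for Gaussian area on
$$\Omega=\Sigma_N\cap\{|r-r_N|\le h,\ |z|\le h\}.$$
By Step 1, the two horizontal wings contribute boundary terms $\pm2\pi+O(N^{-\infty})$, which cancel. The vertical wings contribute equally. Hence
$$\frac{4\pi e^{-h^2/2}v'(h)}{\sqrt{1+v'(h)^2}}=-\int_\Omega e^{-z^2/2}r^{-2}\big((r^2-1)\nu_r^2+\nu_\theta^2\big)+O(N^{-\infty}).$$

By (a) and (b), $\Omega$ has area $O(h)$, and $|r-1|\le|\varepsilon|+2h$ on $\Omega$. By (a), each of the $N$ periods contributes at least $cN^{-2}$ to $\int\nu_\theta^2$. Thus
$$|v'(h)|\le Ch,\qquad v'(h)\le-c/N+Ch(|\varepsilon|+h).$$
We have $h^2=o(1/N)$ and $h|\varepsilon|\le N^{1/2}h^2+N^{-1/2}\varepsilon^2=o(N^{-1}+\varepsilon^2)$. After decreasing $c>0$, we get
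$$J(h)=w(h)\big(2hv(h)+(1-h^2)v'(h)\big)\le-c/N+o(\varepsilon^2).\tag{14}$$

**Step 3: a long wing forces the opposite sign.** Write the equation as
$$v''-a_1zv'+a_0v=O(N^{-\infty}),\qquad a_1=1+v'^2,\quad a_0=a_1\frac{2+v}{1+v}.$$
Put $m=|\varepsilon|+h$. Gronwall's inequality gives $|v|+|v'|\le Cm$ on $[h,5]$.

On $[5,Z']$ we have $a_1\ge1$ and $0\le a_0\le3$. There the operator sends $z^4$ to at most $-z^4/2$, and $e^{z^2/4}$ is also a positive supersolution. The maximum principle bounds $v$. Integrating the first-order equation for $v'$ backwards from $Z'$ then bounds $v'$. The result is
$$|v|+|v'|\le Cm(1+z)^4+Ce^{(z^2-Z'^2)/4}\qquad\text{on }[h,Z'].\tag{15}$$

On each fixed interval $[h,T]$, the Cauchy data give $v=\varepsilon\phi+O(h+\varepsilon^2)$ in $C^1$. Hence $R=\varepsilon^2\phi^2+o(\varepsilon^2+N^{-1})$ there. By (15),
$$|J(Z')|+\int_T^{Z'}w|\phi R|\le Cm^2\int_T^\infty w(1+z)^{11}+CZ^4e^{-Z'^2/2}.$$
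Integrate (3), and let $N\to\infty$ and then $T\to\infty$. Using (4), we obtain
$$J(h)=\big(4\sqrt{2\pi}+o(1)\big)\varepsilon^2+o(N^{-1})+O\big(Z^4e^{-Z'^2/2}\big).$$
Comparison with (14) gives
$$\varepsilon^2+N^{-1}\le CZ^4e^{-Z'^2/2}.$$

Finally, this bound, (15) and Step 1 give $|u-1|\le Ce^{-Z/2}$ on $[1/2,Z-2]$. Interior estimates at scale $1/Z$ give the assertion about derivatives. ∎

### 7.3. No complete examples: part 3

Suppose that such a sequence exists. Let $Z\le\log N$ be the supremum of the heights for which $\Sigma_N\cap\{r\le10,\ d\le z<Z\}$ is a single graph with $|u-1|+|\nabla u|\le1/10$. The assumed convergence gives $Z\to\infty$. Proposition 8 gives $Z=O(\sqrt{\log N})$. We show that $Z$ can be increased by $1$, which is a contradiction.

We use the following consequence of White's local regularity theorem [W]; see the Initial Regularity Theorem in [HMW, §2]. Suppose that smooth properly embedded mean curvature flows have initial surfaces converging locally smoothly, with multiplicity one, in an open set. Then their slices after elapsed times tending to zero converge there in the same way, to the same limit.

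Consider the flows
$$\sqrt{-2\tau}\,\Sigma_N-(Z-10)e_z,\qquad\tau\ge-\tfrac12.$$
By Proposition 8, their initial surfaces converge smoothly to $\mathbb Y$ in $\{r<10,\ |z|<7\}$. Apply the quoted fact at the times $\tau=-1/(2\lambda^2)$, where $1\le\lambda\le1+20/Z$. The heights $\lambda(Z-10)$ cover $[Z-10,Z+1]$. So at these heights, $\Sigma_N\cap\{r\le5\}$ is a single graph that is $o(1)$-close to $\mathbb Y$ in $C^1$.

It remains to exclude other sheets in $5\le r\le10$. Let $q$ be any point at height $Z-10$ with $3\le r(q)\le9$. The closed unit ball about $q$ misses $\Sigma_N$. By comparison with a shrinking sphere, $\Sigma_N$ also misses the ball of radius $\sqrt{2-\lambda^2}$ about $\lambda q$. For our values of $\lambda$ we have $9\lambda+\sqrt{2-\lambda^2}\ge10$. So these balls cover $\{5\le r\le10,\ Z-10\le z\le Z+1\}$.

The defining property of $Z$ therefore holds up to height $Z+1\le\log N$. This contradiction completes the proof. ∎
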